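\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\St}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\wn}[1]{[\![#1]\!]}

\begin{document}

\title[Sharp range of stability for the Boussinesq system]{The sharp range of Sobolev stability in the two-dimensional Boussinesq system with kinematic viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the viscous, non-diffusive Boussinesq system in a periodic channel with no-slip walls. For $k>1$, we prove that a smooth, uniformly decreasing hydrostatic density is stable in $H^k$ if and only if $5/2<k<9/2$. In this range the density converges in $H^k$ to the vertical rearrangement of the initial density, and it converges in $L^2$ at the optimal rate $t^{-k/4}$. Previously, stability was known for $k=4$ and instability for $k<2$.

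The lower threshold is kinematic. Flattening the level curves of a generic $H^{5/2}$ density requires an unbounded shear, and this makes the Sobolev norm unbounded. The upper threshold comes from a quantity that is almost conserved on the walls. The same quantity shows that the decay exponent cannot exceed $9/8$, even for smooth data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the Boussinesq system in the channel $\Omega:=\T\times(0,1)$, where $\T=\R/2\pi\mathbb Z$:
\begin{equation}\label{B}
\begin{cases}
\rho_t+u\cdot\nabla\rho=0,\\
u_t+u\cdot\nabla u=-\nabla p-\rho e_2+\Delta u,\\
\nabla\cdot u=0,
\end{cases}
\qquad u|_{\p\Omega}=0,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{equation}
Here $\rho$ is the density, $u$ is the velocity and $e_2=(0,1)$. Gravity and viscosity are normalized to one. Any density $\rho_s=\rho_s(x_2)$ at rest is a steady state, called a \emph{hydrostatic equilibrium}. We are mainly interested in profiles with
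\begin{equation}\label{gam}
\gamma:=\inf_{[0,1]}(-\rho_s')>0,
\end{equation}
and our goal is to determine the Sobolev spaces in which they are stable.

\subsection{Background}
The system \eqref{B} is globally well posed \cite{HKZ,AKZ}. Its relaxation towards hydrostatic balance under stress-free boundary conditions was studied by Doering, Wu, Zhao and Zheng \cite{DWZZ}. In the stress-free channel, Jang and Kim \cite{JK} proved that an affine profile is stable in $H^k$ for integers $k\ge5$, with $L^2$ decay $t^{-k/4}$.

No-slip walls create boundary layers, and less is known. For the Stokes transport system, which is \eqref{B} without inertia, Dalibard, Guillod and Leblond \cite{DGL} obtained convergence at the rate $t^{-1}$ for small perturbations in $H^6\cap H^2_0$. Park \cite{P2} lowered the regularity to $H^4\cap H^2_0$. The closest work to ours is Park's paper \cite{P1} on \eqref{B} itself. It proves stability for perturbations in $H^4\cap H_0^2$, together with $L^2$ convergence to the vertical rearrangement at the rate $t^{-1}$. It also proves instability under perturbations that are small in $H^k$, $k<2$, by the argument of Kiselev and Yao \cite{KY}. To our knowledge these are the best results available for \eqref{B}; see the comparison in \cite[Section 1]{LW}.

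Two questions are raised in \cite{DGL}. The first is the location of the regularity threshold between stability and instability. The second is whether the optimal decay rate for smooth data is $t^{-9/8}$, as the boundary layer expansion in that paper suggests. For related models the threshold is $k=2$. Stability for all $k>2$ was proved for the incompressible porous media equation by Bianchini, Jo, Park and Wang \cite{BJPW}, and for the Boussinesq system with velocity damping by Bianchini and Conti \cite{BC}. We will see that the answer for \eqref{B} is different.

\subsection{Some observations on the two thresholds}
The discussion in this subsection is heuristic. Linearizing at $\rho_s=1-x_2$ and dropping inertia, one finds for the perturbation $\theta$
\[
\theta_t=u_2=\p_1^2\Delta^{-2}\theta .
\]
A mode with horizontal frequency $1$ and vertical frequency $N$ relaxes in time $N^4$. This explains the rate $t^{-k/4}$.

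While $\theta$ relaxes, the particles move vertically by $-\theta_0$. By incompressibility they move horizontally by $\p_1^{-1}\p_2\theta_0$, so the accumulated shear is $\p_1^{-1}\p_2^2\theta_0$. This is bounded for all $\theta_0\in H^k$ exactly when $k>5/2$. If the shear is large, it amplifies the Sobolev norm of any much finer structure in the density, because that structure is transported before it has time to relax. This nonlinear effect gives the lower threshold.

Finally, $\p_t\Delta^2\theta=\p_1^2\theta$ vanishes on the walls. The trace of $\Delta^2\theta$ is therefore conserved, although $\theta$ decays. This trace is controlled by the $H^k$ norm exactly when $k>9/2$, which gives the upper threshold.

\subsection{Main results}
We call $u_0$ \emph{admissible} if $u_0\in H^2\cap H^1_0$ and $\nabla\cdot u_0=0$. We write $\theta_0:=\rho_0-\rho_s$. The \emph{vertical rearrangement} $\rho_0^*$ is the nonincreasing function of $x_2$ that is equimeasurable with $\rho_0$ on $\Omega$.

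The first theorem is an instability result. It does not require \eqref{gam}.

\begin{theorem}\label{T1}
Let $1<k\le5/2$, let $\rho_s\in C^\infty([0,1])$, and let $u_0$ be admissible. Let $\mathcal Y^k$ be the closure of $C_c^\infty(\Omega)$ in $H^k(\Omega)$. Then the set of $\theta_0\in\mathcal Y^k$ for which
\[
\limsup_{t\to\infty}\|\rho(t)\|_{H^k}=\infty
\]
is a dense $G_\delta$ subset of $\mathcal Y^k$. Moreover, for all $\epsilon,M>0$ there is $\theta_0\in C_c^\infty(\Omega)$ with $\|\theta_0\|_{H^k}<\epsilon$ and $\sup_t\|\rho(t)-\rho_s\|_{H^k}>M$.
\end{theorem}

Our main result is asymptotic stability immediately above this threshold.

\begin{theorem}\label{T2}
Let $5/2<k<9/2$, and let $0\le\sigma<1/2$ satisfy $\sigma>k-4$. Suppose that $\rho_s\in H^{k+1}(0,1)$ satisfies \eqref{gam}. There are $\epsilon_0,C>0$, depending only on $k,\sigma,\gamma$ and $\|\rho_s\|_{H^{k+1}}$, with the following property. If $\theta_0\in H^k\cap H^2_0$, $u_0$ is admissible and
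\[
\epsilon:=\|\theta_0\|_{H^k}+\|u_0\|_{H^{2+\sigma}}\le\epsilon_0,
\]
then the solution of \eqref{B} satisfies
\begin{gather}
\sup_{t\ge0}\big(\|\rho(t)-\rho_s\|_{H^k}+\|u(t)\|_{H^{2+\sigma}}\big)+\sup_{t\ge1}\|u(t)\|_{H^k}+\int_0^\infty\|\nabla u\|_{L^\infty}dt\le C\epsilon,\label{stab}\\
\|\rho(t)-\rho_0^*\|_{L^2}+\|u(t)\|_{H^1}\le \frac{C\epsilon}{(1+t)^{k/4}},\qquad \int_0^\infty(1+t)^{k/2}\|\nabla u\|_{L^2}^2dt\le C\epsilon^2.\label{dec}
\end{gather}
Furthermore, $\rho(t)\to\rho_0^*$ in $H^k(\Omega)$ as $t\to\infty$.
\end{theorem}

The third theorem shows that neither the rate nor the upper bound on $k$ can be improved.

\begin{theorem}\label{T3}
Let $\rho_s\in C^\infty([0,1])$ satisfy \eqref{gam}, and let $u_0=0$.
\begin{enumerate}
\item[(i)] Let $5/2<k<9/2$. There is $c>0$ such that for every $T\ge1$ one can find a nonzero $\theta_0\in C_c^\infty(\Omega)$, arbitrarily small in $H^k$, with
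$\|\rho(T)-\rho_0^*\|_{L^2}\ge cT^{-k/4}\|\theta_0\|_{H^k}$.
\item[(ii)] For all $\epsilon,M>0$ there is $\theta_0\in C^\infty(\overline\Omega)\cap H^2_0$ with $\|\theta_0\|_{H^{9/2}}<\epsilon$ and
$\limsup_{t\to\infty}\|\rho(t)-\rho_s\|_{H^{9/2}}>M$.
\item[(iii)] There is $\phi\in C^\infty(\overline\Omega)\cap H^2_0$ such that, for every $k>9/2$, the solution with $\theta_0=a\phi$ and $a>0$ small enough satisfies
\[
\limsup_{t\to\infty}\|\rho(t)\|_{H^k}=\infty,\qquad\limsup_{t\to\infty}t^{k/4}\|\rho(t)-\rho_0^*\|_{L^2}=\infty .
\]
\end{enumerate}
\end{theorem}

We say that $\rho_s$ is \emph{stable in $H^k$} if $\sup_t\|\rho(t)-\rho_s\|_{H^k}\to0$ as $\|\theta_0\|_{H^k}+\|u_0\|_{H^3}\to0$, with $\theta_0\in H^k\cap H^2_0$ and $u_0$ admissible. The three theorems give the following classification.

\begin{corollary}
Let $\rho_s\in C^\infty([0,1])$ satisfy \eqref{gam}, and let $k>1$. Then $\rho_s$ is stable in $H^k$ if and only if $5/2<k<9/2$.
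\end{corollary}

\begin{remark}\label{Rbc}
The boundary condition on $\theta_0$ is also necessary, up to constants. If $\theta_0$ and $\p_2\theta_0$ are constant on each wall, Theorem~\ref{T2} applies after a small cubic polynomial is added to $\rho_s$. Otherwise $\|\rho(t)\|_{H^k}$ is unbounded for every $k>2$. We prove this at the end of Section~\ref{Sins}.
\end{remark}

\begin{remark}
For $k=4$, Theorem~\ref{T2} gives the density bound and the decay rates of \cite[Theorem 1.3]{P1}, under a weaker assumption on $u_0$. We impose no compatibility condition on $u_t(0)$, which is why the $H^k$ bound on $u$ is stated for $t\ge1$. If $k=4$, $\|u_0\|_{H^4}\le\epsilon$ and $u_t(0)$ vanishes on $\p\Omega$, the proof of Lemma~\ref{Lw} gives this bound for all $t\ge0$.

Theorems~\ref{T2} and \ref{T3}(iii) identify $9/8$ as the critical decay exponent for small smooth data, in agreement with the prediction of \cite{DGL}. We do not prove the upper bound $t^{-9/8}$ at the endpoint. Nor do we decide whether $\rho(t)$ still converges to $\rho_0^*$ in $L^2$ when $k\le5/2$, or when the wall traces are not constant.
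\end{remark}

Several ingredients come from earlier work. The splitting of $u$ into a steady Stokes field and a remainder, the associated Lyapunov functional, and the extra decay of $u_2$ obtained from an estimate on $\p_1\rho$ are ideas of \cite{P1}. Decay through interpolation of the potential energy is developed in \cite{P2,BJPW}. The clamped bilaplacian is the basic operator in \cite{DGL}, and level set coordinates are used in \cite{P2,BCSW,LW}. In Theorem~\ref{T1}, we convert Lagrangian deformation into norm growth as was done for the Euler equations in \cite{Ko,BL}, and we use a Baire argument as in \cite{Ha,AS}.

There are three new points. The first is the lower bound on the shear in Section~\ref{Sins}. The second is a transport estimate in a fractional scale adapted to both the walls and the limit profile (Lemma~\ref{Ltr}). The third is the nonlinear wall estimate in Proposition~\ref{Pwall}.

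\subsection{Organization of the paper}
Section~\ref{Spre} collects standard tools, and Section~\ref{Slya} contains the Lyapunov functional. Theorems~\ref{T1}, \ref{T2} and \ref{T3} are proved in Sections~\ref{Sins}, \ref{Ssta} and \ref{Sopt}, respectively. A smoothing operator is constructed in Appendix~\ref{App}.

\subsection{Notation}
We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if the inequality holds in both directions. The horizontal average of $f$ is $\bar f$, and $\jt:=1+t$. Functions of $x_2$ are also regarded as functions on $\Omega$. The flow of $u$ is $X_t$.

\section{Preliminaries}\label{Spre}

\subsection{Products and compositions}
Besides interpolation and the usual Sobolev product rules, we use the Moser-type inequality
\begin{equation}\label{moser}
\|\p^\alpha a\,\p^{\alpha'}b\|_{H^r}\lesssim\|a\|_{L^\infty}\|b\|_{H^{r+3}}+\|a\|_{H^{r+3}}\|b\|_{L^\infty},\qquad|\alpha|+|\alpha'|=3,\quad r\ge0.
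\end{equation}
We also use that transport by a divergence free field in $L^1_tH^r$, $r>2$, vanishing on $\p\Omega$, propagates $H^{r'}$ regularity continuously in time for $0\le r'\le r$. See \cite[Chapters 2 and 3]{BCD}; on $\Omega$ these facts follow by extension.

Let $k>2$, and let $\Phi$ be a $C^1$ diffeomorphism of class $H^k$ between closed periodic strips. Then $\Phi^{-1}\in H^k$, and $f\mapsto f\circ\Phi$ is bounded on $H^r$ for $0\le r\le k$. The bounds depend only on $\|\Phi\|_{H^k}$ and $\inf|\det D\Phi|$. Moreover, $f\circ\Phi\in H^k$ depends continuously on $(f,\Phi)\in H^k\times H^k$; see \cite{IKT}. Suppose that $\Phi$ maps $\overline\Omega$ to itself and is close to the identity in $H^k$. The identity $\Phi^{-1}-\mathrm{id}=(\mathrm{id}-\Phi)\circ\Phi^{-1}$ and the fundamental theorem of calculus then give
\begin{equation}\label{comp}
\|\Phi^{-1}-\mathrm{id}\|_{H^k}\lesssim\|\Phi-\mathrm{id}\|_{H^k},\qquad\|f\circ\Phi^{\pm1}-f\|_{H^k}\lesssim\|f\|_{H^{k+1}}\|\Phi-\mathrm{id}\|_{H^k}.
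\end{equation}

\subsection{The Stokes operator and the solutions}
Let $\PP$ be the Leray projection, $\St=-\PP\Delta$ the Stokes operator, and $V^r=D(\St^{r/2})\subset H^r$. The following facts are classical \cite{Ga,FM,LM}. The map $\PP:H^\sigma\to V^\sigma$ is bounded for $0\le\sigma<1/2$, and
\begin{gather*}
\|\St^{-1}\PP f\|_{H^{r+2}}\lesssim\|f\|_{H^r}\quad(r\ge-1),\qquad\|\Psi\|_{H^{r+4}}\lesssim\|\Delta^2\Psi\|_{H^r}\quad(\Psi\in H^2_0,\ r\ge0),\\
\|e^{-t\St}f\|_{V^\tau}\lesssim t^{-(\tau-\sigma)/2}e^{-ct}\|f\|_{V^\sigma}\quad(\tau\ge\sigma).
\end{gather*}

For $\rho_0\in H^1$ and admissible $u_0$, the system \eqref{B} has a unique global solution with $\rho\in L^\infty_{loc}H^1$ and $u\in L^\infty_{loc}H^2\cap L^2_{loc}H^3$ \cite{HKZ,AKZ}. This is stated there for smooth bounded domains, and the proof is the same in the channel. In particular $u_t\in L^2_{loc}H^1$, $u$ is continuous in time with values in $H^2$, and $X_t$ is $C^1$.

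Following \cite{P1}, we set
\[
v:=-\St^{-1}\PP(\rho e_2),\qquad w:=u-v .
\]
Taking the curl of the Stokes equation gives
\begin{equation}\label{psi}
v=(-\p_2\Psi,\p_1\Psi),\qquad\Delta^2\Psi=\p_1\rho,\qquad\Psi\in H^2_0,\qquad\bar\Psi=0,
\end{equation}
while the momentum equation becomes
\begin{equation}\label{weq}
\St w=-u_t-\PP(u\cdot\nabla u).
\end{equation}
By incompressibility, $u_2$, $v_2$ and $w_2$ vanish on $\p\Omega$ together with their gradients.

\begin{lemma}\label{Lcont}
Let $\rho_0^n,\rho_0\in H^1$ with $\rho_0^n\to\rho_0$ in $L^2$, and fix an admissible $u_0$. For each $T$ there is $C$, independent of $n$, such that
\[
\|\rho^n-\rho\|_{L^\infty(0,T;L^2)}+\|u^n-u\|_{L^2(0,T;H^2)}\le C\|\rho_0^n-\rho_0\|_{L^2}.
\]
\end{lemma}
\begin{proof}
The forces $\rho^ne_2$ are bounded in $L^\infty_tL^2$, so the two-dimensional Navier--Stokes theory bounds $u^n$ in $L^2(0,T;H^2)$. The differences $\tilde\rho=\rho^n-\rho$ and $\tilde u=u^n-u$ satisfy
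\begin{gather*}
\tfrac d{dt}\|\tilde\rho\|_{L^2}^2\lesssim\|\nabla\rho\|_{L^2}\|\St\tilde u\|_{L^2}\|\tilde\rho\|_{L^2},\\
\tfrac d{dt}\|\nabla\tilde u\|_{L^2}^2+\|\St\tilde u\|_{L^2}^2\lesssim\|\tilde\rho\|_{L^2}^2+(\|u\|_{H^2}^2+\|u^n\|_{H^2}^2)\|\nabla\tilde u\|_{L^2}^2 .
\end{gather*}
Young's and Gr\"onwall's inequalities finish the proof.
\end{proof}

\begin{lemma}\label{Lreg}
Let $k,\sigma$ be as in Theorem~\ref{T2}, and put $\tau:=\max\{k-2,1+\sigma\}$ and $b:=(\tau-\sigma)/2<1$. Let $\rho_0\in H^k$, and let $u_0\in H^{2+\sigma}$ be admissible. Then $u\in L^1_{loc}H^k$, and $z:=u_t$ has $t^b\|z(t)\|_{V^\tau}$ locally bounded. With
\[
\Gamma:=\|\nabla\rho\|_{H^{3/2}}\|u\|_{H^1}+\|u\|_{H^2}\|z\|_{V^\tau},
\]
we have
\begin{align}
\|z(t)\|_{V^\sigma}&\lesssim\|z(0)\|_{V^\sigma}+\int_0^t\Gamma\,dt',\label{z1}\\
\|z(t)\|_{V^\tau}&\lesssim t^{-b}e^{-ct}\|z(0)\|_{V^\sigma}+\int_0^t(t-t')^{-b}e^{-c(t-t')}\Gamma\,dt',\label{z2}\\
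\|w\|_{H^k}&\lesssim\|z\|_{V^\tau}+\|u\|_{H^2}\|u\|_{H^{k-1}}.\label{z3}
\end{align}
\end{lemma}
\begin{proof}
Since $u\in L^2_{loc}H^3$, we have $\rho\in L^\infty_{loc}H^{\min\{k,3\}}$ and hence $v\in L^\infty_{loc}H^k$. Differentiating the momentum equation in time gives
\begin{gather*}
z_t+\St z=\PP\big((u\cdot\nabla\rho)e_2-z\cdot\nabla u-u\cdot\nabla z\big),\\
z(0)=-\St u_0-\PP(u_0\cdot\nabla u_0+\rho_0e_2)\in V^\sigma .
\end{gather*}
The forcing is bounded in $V^\sigma$ by $C\Gamma$, because $\tau\ge1+\sigma$. On short time intervals, the Duhamel map for this linear equation is a contraction both in $L^1_tV^1$, which contains $z$, and in the norm $\sup t^b\|\cdot\|_{V^\tau}$. This gives the regularity of $z$, and then \eqref{z1} and \eqref{z2}. The bound \eqref{z3} follows from \eqref{weq} and $\|u\otimes u\|_{H^{k-1}}\lesssim\|u\|_{L^\infty}\|u\|_{H^{k-1}}$. It shows that $u\in L^1_{loc}H^k$; if $k>4$, we first apply it with $4$ in place of $k$.
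\end{proof}

\section{A Lyapunov functional}\label{Slya}
Define
\[
E_P:=\int_\Omega(\rho-\rho_0^*)x_2\,dx\ge0,\qquad E_T:=E_P+\tfrac12\|u\|_{L^2}^2 .
\]
The energy identity reads $\frac d{dt}E_T=-\|\nabla u\|_{L^2}^2$. Part (a) below is contained in \cite[Proposition 3.2]{P1}, and part (b) is its analogue with one more derivative on $w$.

\begin{proposition}\label{Plya}
Let $\rho_0\in H^1\cap L^\infty$, and let $u_0$ be admissible.
\begin{enumerate}
\item[(a)] We have $\int_0^\infty\|\nabla v\|_{L^2}^2dt<\infty$. In particular, there are $t_n\to\infty$ such that $\p_1\rho(t_n)\to0$ in the sense of distributions.
\item[(b)] There is $C_1=C_1(\|\rho_0\|_{L^\infty})$ such that, as long as $\|u\|_{L^\infty}\le1$,
\begin{equation}\label{lya}
\frac{d\mathcal E}{dt}\le-\mathcal D,\qquad\mathcal E:=C_1E_T+\|\nabla w\|_{L^2}^2,\qquad\mathcal D:=\|\nabla u\|_{L^2}^2+\|\St w\|_{L^2}^2 .
\end{equation}
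\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{weq}, $w_t+\St w=-v_t-\PP(u\cdot\nabla u)$. Also $v_t=\St^{-1}\PP(\nabla\cdot(\rho u)e_2)$, so that $\|v_t\|_{L^2}\lesssim\|\rho_0\|_{L^\infty}\|\nabla u\|_{L^2}$. Testing with $w$ and using Ladyzhenskaya's inequality, we get
\[
\tfrac d{dt}\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2\lesssim(\|\rho_0\|_{L^\infty}^2+\|u\|_{L^2}^2)\|\nabla u\|_{L^2}^2 .
\]
The right side is integrable in time by the energy identity. Together with \eqref{psi}, this proves (a). Testing with $\St w$ gives
\[
\tfrac d{dt}\|\nabla w\|_{L^2}^2+\|\St w\|_{L^2}^2\lesssim(\|\rho_0\|_{L^\infty}^2+\|u\|_{L^\infty}^2)\|\nabla u\|_{L^2}^2,
\]
and (b) follows.
\end{proof}

\section{Long-time instability for \texorpdfstring{$k\le5/2$}{k<=5/2}}\label{Sins}
In this section $1<k\le5/2$, and $\rho_s$ and $u_0$ are as in Theorem~\ref{T1}. For $M>0$, let
\[
\mathcal F_M:=\{\theta_0\in\mathcal Y^k:\ \sup_{t\ge0}\|\rho(t)\|_{H^k}\le M\}.
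\]
This set is closed, by Lemma~\ref{Lcont} and weak lower semicontinuity of the norm. We will show that its interior is empty. The first lemma says that an interior point has a uniformly Lipschitz flow.

\begin{lemma}\label{Lpass}
Suppose that $\theta_0\in C_c^\infty(\Omega)$ and that $\mathcal F_M$ contains the ball of radius $r$ about $\theta_0$. Then $\sup_t\|DX_t\|_{L^\infty}\le L$, where $L$ depends only on $k$, $M$ and $r$.
\end{lemma}
\begin{proof}
Fix $t>0$ and $x_0\in\Omega$, and put $P:=DX_t(x_0)$. Choose a nonzero radial $\psi\in C_c^\infty(\R^2)$, depending only on $k$ and $r$, such that $n^{1-k}\psi(n(\cdot-x_0))$ has $H^k$ norm less than $r$ for large $n$. Let $(\rho^n,u^n)$ be the solution with
\[
\rho_0^n=\rho_0+n^{1-k}\psi(n(\cdot-x_0)).
\]
Since $\|\rho_0^n-\rho_0\|_{L^2}=O(n^{-k})$, Lemma~\ref{Lcont} gives $\|u^n-u\|_{L^1(0,t;L^\infty)}=O(n^{-k})$. By Gr\"onwall's inequality, the inverse flows $Y^n=(X_t^n)^{-1}$ and $Y=X_t^{-1}$ satisfy $\|Y^n-Y\|_{L^\infty}=O(n^{-k})$. Now
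\[
\rho^n(t)-\rho(t)=\rho_0\circ Y^n-\rho_0\circ Y+n^{1-k}\psi(n(Y^n-x_0)).
\]
Since $k>1$, it follows that
\[
f_n(y):=n^{k-1}(\rho^n-\rho)\big(t,X_t(x_0)+y/n\big)\longrightarrow\psi(P^{-1}y)
\]
locally uniformly on $\R^2$.

The homogeneous Sobolev--Slobodeckij seminorm of order $k$ is invariant under this rescaling. On each fixed ball, the seminorm of $f_n$ is thus at most $C\|\rho^n(t)-\rho(t)\|_{H^k}\le 2CM$ for large $n$. Using lower semicontinuity, $\det P=1$ and the radial symmetry of $\psi$, we obtain
\[
M^2\gtrsim\|\psi\circ P^{-1}\|_{\dot H^k(\R^2)}^2\approx\int_{\R^2}|P^{-T}\eta|^{2k}|\hat\psi(\eta)|^2d\eta\ge c_\psi|P^{-1}|^{2k}=c_\psi|P|^{2k}.\qedhere
\]
\end{proof}

The second lemma shows that a uniformly Lipschitz flow constrains the initial level curves.

\begin{lemma}\label{Lgeo}
Let $\rho_0$ be smooth, and suppose that $\sup_t\|DX_t\|_{L^\infty}\le L$. Let $h(x_1,c)$ be a smooth function on a closed rectangle $I_0\times J$, with values in $(0,1)$, such that
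\[
\rho_0(x_1,h(x_1,c))=c,\qquad|\nabla h|+|\p_ch|^{-1}\le A .
\]
Then, for any two intervals $I,I'\subset I_0$, the function
\[
c\longmapsto\int_I\p_ch(x_1,c)\,dx_1\Big/\int_{I'}\p_ch(x_1,c)\,dx_1
\]
is Lipschitz on $J$, with a constant depending only on $L$, $A$, $|I|$ and $|I'|$.
\end{lemma}
\begin{proof}
The maps $X_t$ preserve area, so their inverses are also $L$-Lipschitz. Take $t_n$ from Proposition~\ref{Plya}(a). Along a subsequence, $X_{t_n}$ and its inverse converge uniformly. The limit $X$ is bi-Lipschitz and preserves area, and $\rho(t_n)\to\rho_\infty:=\rho_0\circ X^{-1}$ uniformly. Hence $\rho_\infty$ depends only on $x_2$.

Let $\Xi(x_1,c):=X(x_1,h(x_1,c))$, lifted to $\R\times(0,1)$. Its Lipschitz constant is at most $C(A)L$, and $\rho_\infty(\Xi_2)=c$. We claim that $\Xi_2$ does not depend on $x_1$. Otherwise $\rho_\infty$ would be constant on an open strip that meets a curve $\Xi(\cdot,c)$. Then $\rho_0$ would be constant near a point of its level curve, contradicting $\p_2\rho_0=1/\p_ch\ne0$.

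Computing the Jacobian of $\Xi$, we find $|\p_1\Xi_1|\,|\Xi_2'(c)|=|\p_ch|$ almost everywhere. Each function $\Xi_1(\cdot,c)$ is injective, hence monotone. Let $\ell_I(c)$ be the length of $\Xi_1(I,c)$. Then
\[
\ell_I(c)\,|\Xi_2'(c)|=\Big|\int_I\p_ch\,dx_1\Big|\qquad\text{for almost every }c.
\]
The ratio in the statement therefore equals $\ell_I/\ell_{I'}$. Both lengths are Lipschitz in $c$ with constant $C(A)L$. Moreover $\ell_I\le C(A)L|I|$ and $\ell_{I'}\ge|I'|/(C(A)L)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Suppose that $\mathcal F_M$ contains a ball of radius $2r$ about $\theta_*$. After shrinking the ball and moving its center, we may assume that $\theta_*\in C_c^\infty(\Omega)$ and that $\rho_*:=\rho_s+\theta_*$ has $\p_2\rho_*\ne0$ at some point of $\Omega$. Near that point, the level curves of $\rho_*$ are graphs $x_2=h_*(x_1,c)$, with $(x_1,c)$ in a rectangle $I_0\times J$.

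Fix disjoint intervals $I,I'\subset I_0$ and $\chi\in C_c^\infty(I)$ with $\int\chi=1$. For $\eta\in C_c^\infty(J)$ small in $H^{5/2}(\R)$, and hence in $C^1$, put
\[
h(x_1,c):=h_*(x_1,c)+\chi(x_1)\eta(c).
\]
Define $\rho_0$ by $\rho_0(x_1,h(x_1,c))=c$ on the image of the rectangle, and by $\rho_0=\rho_*$ elsewhere. Then $\rho_0-\rho_s\in C_c^\infty(\Omega)$, and \eqref{comp} gives $\|\rho_0-\rho_*\|_{H^{5/2}}\lesssim\|\eta\|_{H^{5/2}}$. For all sufficiently small $\eta$, Lemmas~\ref{Lpass} and \ref{Lgeo} therefore apply with uniform constants. They show that
\[
\Big(\int_I\p_ch_*\,dx_1+\eta'(c)\Big)\Big/\int_{I'}\p_ch_*\,dx_1
\]
is Lipschitz, uniformly in $\eta$. So $\|\eta''\|_{L^\infty}$ is bounded on a ball of $C_c^\infty(J)$ in the $H^{5/2}$ norm. This is false, because $H^{1/2}$ does not embed into $L^\infty$ in one dimension.

Each $\mathcal F_M$ is thus closed and nowhere dense. By Baire's theorem, the complement of $\bigcup_{M\in\mathbb N}\mathcal F_M$ is a dense $G_\delta$ set. Since $u\in L^2_{loc}H^3$, the norm $\|\rho(t)\|_{H^k}$ is bounded on bounded time intervals, and the first assertion follows. The second holds because the complement of $\mathcal F_M$ is open and dense, so it contains arbitrarily small elements of $C_c^\infty(\Omega)$.
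\end{proof}

\begin{proof}[Proof of Remark~\ref{Rbc}]
Suppose that $\rho(t)$ is bounded in $H^k$ for some $k>2$. By compactness and Proposition~\ref{Plya}(a), $\rho(t_n)$ converges in $C^1(\overline\Omega)$ to a function of $x_2$ along some sequence $t_n\to\infty$. The flow fixes the walls, so $\rho(t)=\rho_0$ there, and $\rho_0$ must be constant on each wall. On the walls we also have $\p_1X_t=e_1$, hence $\p_2(X_t)_2=1$. It follows that $\p_2\rho(t)=\p_2\rho_0$ on the walls, so $\p_2\rho_0$ is constant on each wall as well.
\end{proof}

\section{Asymptotic stability for \texorpdfstring{$5/2<k<9/2$}{5/2<k<9/2}}\label{Ssta}
Throughout this section we assume the hypotheses of Theorem~\ref{T2}. Implicit constants depend only on $k,\sigma,\gamma$ and $\|\rho_s\|_{H^{k+1}}$. We fix $0<\delta<\min\{1/6,\,k-5/2\}$ and write $R:=\rho_0^*$.

\subsection{The vertical displacement}
Instead of $\rho-\rho_s$, we estimate the height of each particle above its final level. This unknown tends to zero. It also solves a transport equation in which the profile $R$, whose regularity is limited, does not appear.

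\begin{lemma}\label{Ldis}
If $\epsilon_0$ is small, then $\|R-\rho_s\|_{H^k}\lesssim\epsilon$. Moreover $\rho_0=R(\zeta_0)$, where $\zeta_0=x_2-\xi_0$ is equimeasurable with $x_2$, $\xi_0\in H^k\cap H^2_0$ and $\|\xi_0\|_{H^k}\lesssim\epsilon$.
\end{lemma}
\begin{proof}
The function $\rho_0$ is decreasing in $x_2$ and has the same range as $\rho_s$. Put $y:=\rho_s^{-1}(\rho_0)$. Then
\[
y-x_2=\theta_0\int_0^1(\rho_s^{-1})'(\rho_s+\lambda\theta_0)\,d\lambda,
\]
so $y-x_2\in H^k\cap H^2_0$, with norm $O(\epsilon)$. Let $h(x_1,\cdot)$ be the inverse of $y(x_1,\cdot)$. By \eqref{comp}, both $h-x_2$ and $\bar h-x_2$ are $O(\epsilon)$ in $H^k$, and they belong to $H^2_0$. Since $|\{y<c\}|=2\pi\bar h(c)$, the function $\zeta_0:=\bar h(y)$ is equimeasurable with $x_2$. We have $\rho_0=(\rho_s\circ\bar h^{-1})(\zeta_0)$, and hence $R=\rho_s\circ\bar h^{-1}$. The bounds follow from \eqref{comp}.
\end{proof}

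Define $\zeta:=\zeta_0\circ X_t^{-1}$, $\xi:=x_2-\zeta$ and $g:=-R'$. Then $g\in H^{k-1}(0,1)\subset C^1([0,1])$ and $g\ge\gamma/2$. Furthermore
\begin{equation}\label{xi}
\rho=R(\zeta),\qquad\xi_t+u\cdot\nabla\xi=u_2,\qquad\p_1\rho=g(\zeta)\p_1\xi .
\end{equation}
By Lemma~\ref{Lreg}, $\xi$ is continuous in time with values in $H^k$. As in the proof of Remark~\ref{Rbc}, the wall values of $\zeta$ and $\p_2\zeta$ are conserved, so $\xi(t)\in H^2_0$.

For $T>0$, let
\[
m:=\epsilon+\sup_{[0,T]}\|\xi\|_{H^k}+\|\p_1\xi\|_{L^2(0,T;H^{k-2})}.
\]
In the next three subsections we assume that
\begin{equation}\label{boot}
m+\sup_{[0,T]}\|u\|_{H^2}+\int_0^T\|\nabla u\|_{L^\infty}dt\le\delta_0,
\end{equation}
where $\delta_0$ is a small constant. No implicit constant depends on $T$ or $\delta_0$. Under \eqref{boot} we have $-\p_2\rho\approx1$ and $\|g(\zeta)\|_{H^{k-1}}\lesssim1$. By \eqref{psi} and \eqref{xi},
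\begin{equation}\label{vtop}
\|v\|_{H^{k+1}}\lesssim\|\p_1\rho\|_{H^{k-2}}\lesssim\|\p_1\xi\|_{H^{k-2}} .
\end{equation}

\begin{lemma}\label{Lpot}
Under \eqref{boot}, $E_P\approx\|\xi\|_{L^2}^2\approx\|\rho-R\|_{L^2}^2\approx\|\rho-\bar\rho\|_{L^2}^2$.
\end{lemma}
\begin{proof}
Let $Q'=R$. Equimeasurability gives $\int Q(\zeta)=\int Q(x_2)$ and $\int R(\zeta)\zeta=\int R(x_2)x_2$. Therefore
\[
E_P=\int R(\zeta)\xi\,dx=\int\big(Q(\zeta)+Q'(\zeta)\xi-Q(\zeta+\xi)\big)dx\approx\|\xi\|_{L^2}^2,
\]
since $-Q''=g\approx1$. Also $|\rho-R|\approx|\xi|$. Rearrangement is a contraction in $L^2$ and $\bar\rho$ is decreasing, so $\|R-\bar\rho\|_{L^2}\le\|\rho-\bar\rho\|_{L^2}$. Hence $\|\rho-\bar\rho\|_{L^2}\le\|\rho-R\|_{L^2}\le2\|\rho-\bar\rho\|_{L^2}$.
\end{proof}

\subsection{Evolution of the highest norm}
We equip $L^2(\Omega)$ with the inner product $\langle f,h\rangle:=\int fh\,g\,dx$. The operator $g^{-1}\Delta^2$ with domain $H^4\cap H^2_0$ is positive and self-adjoint for this product, and it commutes with $\p_1$. Set
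\[
\Lambda:=(g^{-1}\Delta^2)^{1/4},\qquad Z^r:=D(\Lambda^r),\qquad\|f\|_r:=\langle\Lambda^rf,\Lambda^rf\rangle^{1/2}.
\]
Let $\widetilde H^r$ be the space of functions whose extension by zero lies in $H^r(\T\times\R)$. With equivalent norms,
\begin{equation}\label{scale}
Z^r=\widetilde H^r\quad(0\le r<5/2),\qquad Z^r=H^r\cap H^2_0\quad(2\le r<9/2).
\end{equation}
For $r\le4$, this follows by interpolation from $Z^0=L^2$, $Z^2=H^2_0$ and $Z^4=H^4\cap H^2_0$; see \cite[Chapter 1]{LM}. For $4<r<9/2$, it follows from elliptic regularity, because $Z^{r-4}=H^{r-4}$ and $g^{\pm1}\in C^1$. In particular $\|f\|_{H^r}\lesssim\|f\|_r$, and the two norms are equivalent on $Z^r$ unless $r\in\{1/2,3/2\}$. Since $\p_1$ commutes with $\Lambda$, it maps $Z^{r+1}$ into $Z^r$.

By \eqref{psi} and \eqref{xi},
\begin{equation}\label{xieq}
\xi_t+u\cdot\nabla\xi=\p_1\Lambda^{-4}\big((1+\beta)\p_1\xi\big)+w_2,\qquad\beta:=\frac{g(\zeta)}{g(x_2)}-1 .
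\end{equation}
We have $\|\beta\|_{H^{k-1}}\lesssim1$ and $\|\beta\|_{L^2}\lesssim\delta_0$. By interpolation, $\|\beta\|_{H^{k-3/2}}\lesssim\delta_0^{1/(2k-2)}$. Since $k-3/2>\max\{1,k-2\}$, this norm controls multiplication on $Z^{k-2}=\widetilde H^{k-2}$. For $\delta_0$ small we thus have
\begin{equation}\label{beta}
\|\beta\p_1\xi\|_{k-2}\le C\delta_0^{1/(2k-2)}\|\p_1\xi\|_{k-2}.
\end{equation}

The linear part of \eqref{xieq} is dissipative in every $Z^r$. To estimate the transport term in these nonlocal norms, we use Peetre's $K$-functional. For $N\ge1$, put
\[
f_N:=(1+N^{-8}\Lambda^8)^{-1}f,\qquad f^N:=f-f_N=N^{-8}\Lambda^8f_N,\qquad K_N(f,h):=\langle f,h^N\rangle .
\]
Then $K_N(f):=K_N(f,f)=\|f^N\|_0^2+N^{-8}\|f_N\|_4^2$. For $0<r<4$, let $d\mu_r=N^{2r-1}dN$ on $[1,\infty)$, and let $\mu_0$ be the unit mass at $N=1$. The spectral theorem gives
\begin{equation}\label{Kn}
\int K_N(f)\,d\mu_r\approx\|f\|_r^2\quad(0\le r<4),\qquad\int N^{-2}\|f_N\|_1^2\,d\mu_r\lesssim\|f\|_r^2\quad(0\le r<1).
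\end{equation}

For $f\in H^1$, define
\[
\mathcal T_N(f):=\langle u\cdot\nabla f,f^N\rangle=-\frac12\int u_2g'f^2dx+\int f\,u\cdot\nabla(gf_N)\,dx .
\]
The last expression extends $\mathcal T_N$ continuously to $L^2$. Suppose that $f\in C_tL^2$ solves $f_t+u\cdot\nabla f=H$ with $H\in L^1_tL^2$. Writing $K_N(f)=\|f\|_0^2-\langle f,f_N\rangle$, and using that $u\in L^1_tW^{1,\infty}$, we obtain
\begin{equation}\label{Kev}
\tfrac12\tfrac d{dt}K_N(f)=-\mathcal T_N(f)+K_N(H,f).
\end{equation}

In Appendix~\ref{App} we construct linear operators $S_N$ with the following properties. If $a$ is Lipschitz and vanishes on $\p\Omega$, then $S_Na$ is smooth, vanishes on $\p\Omega$, and satisfies
\begin{gather}
\|a-S_Na\|_{L^\infty}\lesssim N^{-1}\|\nabla a\|_{L^\infty},\qquad\|\nabla^jS_Na\|_{L^\infty}\lesssim N^{j-1}\|\nabla a\|_{L^\infty}\quad(1\le j\le4),\label{S1}\\
\int\kappa_N(a)^2d\mu_r\lesssim\|a\|_{H^r}^2\quad(1<r<4),\label{S2}
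\end{gather}
where $\kappa_N(a):=\|a-S_Na\|_{L^2}+N^{-4}\|S_Na\|_{H^4}$.

\begin{lemma}\label{Ltr}
For $f\in L^2$ and $N\ge1$,
\begin{align}
|\mathcal T_N(f)|&\lesssim\|\nabla u\|_{L^\infty}K_N(f)+K_N(f)^{1/2}\sum_{i=1}^2\kappa_N(u_i)\|\p_if_N\|_{L^\infty},\label{tra}\\
|\mathcal T_N(f)|&\lesssim\|\nabla u\|_{L^\infty}\big(K_N(f)+N^{-2}\|f_N\|_1^2\big).\label{trb}
\end{align}
\end{lemma}
\begin{proof}
By density we may assume that $f\in H^1$. Put $U:=S_Nu$ and split
\[
\mathcal T_N(f)=\langle u\cdot\nabla f^N,f^N\rangle+\langle(u-U)\cdot\nabla f_N,f^N\rangle+\langle U\cdot\nabla f_N,f^N\rangle .
\]
The first term equals $-\frac12\int u_2g'|f^N|^2$, which is $O(\|\nabla u\|_{L^\infty}K_N(f))$.

For the third term, note that $\Delta^2f_N=g\Lambda^4f_N\in H^1$, so $f_N\in H^5$. Both $U$ and $\nabla f_N$ vanish on $\p\Omega$, and hence $U\cdot\nabla f_N\in H^4\cap H^2_0=Z^4$. We may therefore move $\Lambda^4$ across the inner product:
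\begin{align*}
\langle U\cdot\nabla f_N,f^N\rangle&=N^{-8}\int g^{-1}\Delta^2(U\cdot\nabla f_N)\,\Delta^2f_N\,dx\\
&=N^{-8}\int g^{-1}[\Delta^2,U\cdot\nabla]f_N\,\Delta^2f_N\,dx-\frac{N^{-8}}2\int\nabla\cdot(U/g)\,|\Delta^2f_N|^2dx .
\end{align*}
By \eqref{S1}, the last term is also $O(\|\nabla u\|_{L^\infty}K_N(f))$. Consequently
\[
|\mathcal T_N(f)|\lesssim\|\nabla u\|_{L^\infty}K_N(f)+K_N(f)^{1/2}\Big(\|(u-U)\cdot\nabla f_N\|_{L^2}+N^{-4}\|[\Delta^2,U\cdot\nabla]f_N\|_{L^2}\Big).
\]
Applying \eqref{moser} to $\nabla U_i$ and $\p_if_N$, we bound the parenthesis by a constant times
\[
\|\nabla u\|_{L^\infty}N^{-4}\|f_N\|_4+\sum_i\kappa_N(u_i)\|\p_if_N\|_{L^\infty}.
\]
This gives \eqref{tra}. Using \eqref{S1} and interpolation instead, we bound it by a constant times
\[
\|\nabla u\|_{L^\infty}\sum_{j=1}^4N^{-j}\|f_N\|_j\lesssim\|\nabla u\|_{L^\infty}\big(N^{-1}\|f_N\|_1+N^{-4}\|f_N\|_4\big),
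\]
which gives \eqref{trb}.
\end{proof}

It is important that \eqref{tra} pairs $u_i$ only with $\p_if$. The slowly decaying component $u_1$ then meets $\p_1\xi$, which is controlled by the dissipation. Define
\begin{equation}\label{Theta}
\Theta:=\|\nabla v\|_{L^\infty}\|\xi\|_{H^k}+\|v\|_{H^k}\|\p_1\xi\|_{H^{1+\delta}}+\|v_2\|_{H^k}\|\xi\|_{H^{2+\delta}}+\|w\|_{H^k}.
\end{equation}

\begin{proposition}\label{Ptop}
Under \eqref{boot},
\begin{equation}\label{top}
\sup_{[0,T]}\|\xi\|_k^2+\int_0^T\|\p_1\xi\|_{k-2}^2dt\lesssim\epsilon^2+m\int_0^T\Theta\,dt .
\end{equation}
If \eqref{boot} holds for all $T$, $\Theta\in L^1(0,\infty)$ and $\xi(t)\to0$ in $L^2$, then $\xi(t)\to0$ in $H^k$.
\end{proposition}
\begin{proof}
Let $j=0$ if $k<4$, and $j=4$ if $k\ge4$. Put $r:=k-j$ and $f:=\Lambda^j\xi$. From \eqref{xieq} we obtain, in the sense of distributions,
\[
f_t+u\cdot\nabla f=\p_1\Lambda^{j-4}\big((1+\beta)\p_1\xi\big)+\Lambda^jw_2-G,
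\]
where $G=0$ if $j=0$, and
\[
G=g^{-1}[\Delta^2,u\cdot\nabla]\xi-u_2\,(1/g)'\Delta^2\xi\qquad\text{if }j=4 .
\]
We apply \eqref{Kev}, integrate by parts in $x_1$, and use the Cauchy--Schwarz inequality for $K_N$. This gives
\begin{equation}\label{Kin}
\tfrac d{dt}K_N(f)+K_N(\Lambda^{j-2}\p_1\xi)\le\mathcal R_N,
\end{equation}
where
\[
\mathcal R_N:=2|\mathcal T_N(f)|+K_N\big(\Lambda^{j-2}(\beta\p_1\xi)\big)+2K_N(\Lambda^jw_2-G)^{1/2}K_N(f)^{1/2}.
\]
We claim that
\begin{equation}\label{Rn}
\int\mathcal R_N\,d\mu_r\lesssim m\Theta+\|\beta\p_1\xi\|_{k-2}^2 .
\end{equation}
In both cases $w_2\in H^k\cap H^2_0=Z^k$, so $\|\Lambda^jw_2\|_r\lesssim\|w\|_{H^k}$. We also use below that $u=v+w$, $\|\nabla w\|_{L^\infty}\lesssim\|w\|_{H^k}$ and $\|\xi\|_{H^k}\le m\le1$.

\textbf{The case $k<4$.} The map $f\mapsto f_N$ is a contraction on every $Z^{r'}$ and commutes with $\p_1$. Hence
\[
\|\p_1\xi_N\|_{L^\infty}\lesssim\|\p_1\xi\|_{H^{1+\delta}},\qquad\|\p_2\xi_N\|_{L^\infty}\lesssim\|\xi\|_{H^{2+\delta}} .
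\]
By \eqref{tra}, \eqref{S2} and \eqref{Kn}, we get $\int|\mathcal T_N(\xi)|\,d\mu_k\lesssim m\Theta$. The other two terms are bounded using \eqref{Kn}.

\textbf{The case $k\ge4$.} Here $0\le r<1/2$, so \eqref{trb} and \eqref{Kn} give
\[
\int|\mathcal T_N(f)|\,d\mu_r\lesssim\|\nabla u\|_{L^\infty}\|\xi\|_k^2\lesssim m\Theta .
\]
In this case $g\in C^2$. Since $Z^r=H^r$, the inequality \eqref{moser} yields
\[
\|G\|_r\lesssim\|\nabla u\|_{L^\infty}\|\xi\|_{H^k}+\sum_i\|u_i\|_{H^k}\|\p_i\xi\|_{L^\infty}\lesssim\Theta .
\]
This completes the proof of \eqref{Rn}.

We now integrate \eqref{Kin} in time and then against $\mu_r$. The last term of \eqref{Rn} is absorbed by means of \eqref{beta}, and \eqref{top} follows.

For the last assertion, first let $k\ne4$. By \eqref{Rn} and \eqref{top}, $\mathcal R_N$ is integrable with respect to $d\mu_r\,dt$. Integrating \eqref{Kin} over $N\ge N_0$ only, we see that
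\[
\sup_t\int_{N\ge N_0}K_N(f(t))\,d\mu_r\to0\qquad\text{as }N_0\to\infty .
\]
For fixed $N_0$, the integral over $N\le N_0$ is at most $C(N_0)\|f(t)\|_0^2$. This tends to zero as $t\to\infty$, by interpolation between $L^2$ and $H^k$.

If $k=4$, the argument above bounds $\sup_N\mathcal R_N$ by the right side of \eqref{Rn}. Moreover $\mathcal R_N\to0$ as $N\to\infty$ for almost every $t$, by \eqref{trb} and the spectral theorem. Dominated convergence in \eqref{Kin} gives $\sup_tK_N(f(t))\to0$. Since $\|f\|_0^2\le K_N(f)+N^8\|\xi\|_0^2$, the conclusion follows again.
\end{proof}

\subsection{Decay rates from the energy structure}
For a function $F$ of time, let $\wn{F}_a:=\|\jt^aF\|_{L^2(0,T)}$. We will repeatedly use that
\[
\wn{F_0^{1-\lambda}F_1^{\lambda}}_{(1-\lambda)a_0+\lambda a_1}\le\wn{F_0}_{a_0}^{1-\lambda}\wn{F_1}_{a_1}^{\lambda},\qquad\|F\|_{L^1(0,T)}\lesssim\wn{F}_a\quad\text{if }a>1/2 .
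\]

\begin{proposition}\label{Pdec}
Under \eqref{boot}, the following estimates hold on $[0,T]$:
\begin{gather}
\|u(t)\|_{H^1}\lesssim m\jt^{-k/4},\qquad\|\xi(t)\|_{H^r}\lesssim m\jt^{-(k-r)/4}\quad(0\le r\le k),\label{d1}\\
\wn{\|u\|_{H^1}+\|w\|_{H^2}}_{k/4}\lesssim m,\qquad\int_0^T\|u\|_{H^1}dt\lesssim\epsilon^{1/10}m^{9/10},\label{d2}\\
\wn{\|v\|_{H^r}}_{(k+1-r)/4}\lesssim m\quad(1\le r\le k+1),\label{d3}\\
\wn{\|v_2\|_{H^2}}_{k/4}\lesssim m .\label{d4}
\end{gather}
\end{proposition}
\begin{proof}
Let $\mathcal E$ and $\mathcal D$ be as in \eqref{lya}. By Lemma~\ref{Lpot} and $\|v\|_{H^1}\lesssim\|\rho-R\|_{L^2}$, we have
\[
\mathcal E\approx\|\xi\|_{L^2}^2+\|u\|_{H^1}^2,\qquad\mathcal D\gtrsim\|u\|_{H^1}^2+\|v\|_{H^1}^2+\|w\|_{H^2}^2 .
\]
In particular $\mathcal E(0)\lesssim\epsilon^2$. Lemma~\ref{Lpot}, Poincar\'e's inequality in $x_1$ and \eqref{psi} give $\|\xi\|_{L^2}\lesssim\|\p_1\rho\|_{L^2}\lesssim\|v\|_{H^3}$. By interpolation,
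\[
\mathcal E\lesssim\mathcal D+\mathcal D^{1-2/k}\|v\|_{H^{k+1}}^{4/k}.
\]
Let $W:=(t_0+t)^{k/2}$, where $t_0$ is a large constant. Then Young's inequality gives
\[
W'\mathcal E\le\tfrac12W\mathcal D+C\|v\|_{H^{k+1}}^2 .
\]
Multiplying \eqref{lya} by $W$ and using \eqref{vtop}, we obtain
\[
\sup_{[0,T]}W\mathcal E+\int_0^TW\mathcal D\,dt\lesssim\epsilon^2+\int_0^T\|v\|_{H^{k+1}}^2dt\lesssim m^2 .
\]
This proves \eqref{d1}, by interpolation, and the first part of \eqref{d2}. It also proves \eqref{d3} for $r=1$. The case $r=k+1$ is \eqref{vtop}, and the other cases follow by interpolation.

Without the weight, \eqref{lya} gives $\wn{\|u\|_{H^1}}_0\lesssim\epsilon$. Interpolating, we get $\wn{\|u\|_{H^1}}_{9k/40}\lesssim\epsilon^{1/10}m^{9/10}$. Since $9k/40>1/2$, the second part of \eqref{d2} follows.

It remains to prove \eqref{d4}. Put $q_1:=\p_1\rho$ and $q_2:=-\p_2\rho\approx1$. Along trajectories,
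\[
\dot q_1=-\p_1u_1\,q_1+\p_1u_2\,q_2,\qquad\dot q_2=\p_2u_1\,q_1-\p_2u_2\,q_2 .
\]
Since $|q_1|\lesssim1$, the functional $J:=\int q_1^2/q_2\,dx$ satisfies
\[
\frac{dJ}{dt}\le2\int\p_1\rho\,\p_1u_2\,dx+C\|\nabla u\|_{L^\infty}J .
\]
Using \eqref{psi} and $u_2\in H^2_0$, we compute
\[
2\int\p_1\rho\,\p_1u_2\,dx=-2\int\Delta v_2\,\Delta u_2\,dx\le-\|\Delta v_2\|_{L^2}^2+\|\Delta w_2\|_{L^2}^2 .
\]
We multiply by $\jt^{k/2}$ and apply Gr\"onwall's inequality, recalling \eqref{boot} and $J\lesssim\|v\|_{H^3}^2$. The result is
\[
\wn{\|\Delta v_2\|_{L^2}}_{k/4}^2\lesssim J(0)+\wn{\|v\|_{H^3}}_{(k-2)/4}^2+\wn{\|w\|_{H^2}}_{k/4}^2\lesssim m^2 .
\]
As $v_2\in H^2_0$, this is \eqref{d4}.
\end{proof}

\subsection{Time integrability of the error terms}

\begin{lemma}\label{Lw}
Under \eqref{boot},
\[
\int_0^T\|w\|_{H^k}dt\lesssim\epsilon^{1/10}m^{9/10},\qquad\sup_{[0,T]}\|u\|_{H^{2+\sigma}}+\sup_{1\le t\le T}\|u\|_{H^k}\lesssim m .
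\]
\end{lemma}
\begin{proof}
We use Lemma~\ref{Lreg}. Since $\PP(\rho_se_2)=0$, we have $\|z(0)\|_{V^\sigma}\lesssim\epsilon$. Also $\Gamma\lesssim\|u\|_{H^1}+\delta_0\|z\|_{V^\tau}$. Integrating \eqref{z2} in time, absorbing the term with $\delta_0$, and then using \eqref{z1} and \eqref{d2}, we find
\[
\int_0^T\|z\|_{V^\tau}dt+\sup_{[0,T]}\|z\|_{V^\sigma}\lesssim\epsilon+\int_0^T\|u\|_{H^1}dt\lesssim\epsilon^{1/10}m^{9/10}.
\]
Taking a weighted supremum in \eqref{z2} and using $\|u\|_{H^1}\lesssim m$ gives, in the same way, $\min\{t,1\}^b\|z(t)\|_{V^\tau}\lesssim m$.

By interpolation and \eqref{vtop},
\[
\|u\|_{H^2}\|u\|_{H^{k-1}}\lesssim\|u\|_{H^1}\|u\|_{H^k}\lesssim\|u\|_{H^1}+\delta_0\|w\|_{H^k}.
\]
So \eqref{z3} becomes $\|w\|_{H^k}\lesssim\|z\|_{V^\tau}+\|u\|_{H^1}$. Finally, \eqref{weq} gives
\[
\|u\|_{H^{2+\sigma}}\lesssim\|v\|_{H^k}+\|z\|_{V^\sigma}+\delta_0\|u\|_{H^2}.
\]
Since $\|v\|_{H^k}\lesssim m$, all the stated bounds follow.
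\end{proof}

The next lemma is where the threshold $k>5/2$ plays its decisive role.

\begin{lemma}\label{Lint}
Under \eqref{boot},
\[
\int_0^T\|\nabla u\|_{L^\infty}dt\lesssim m,\qquad\int_0^T\Theta\,dt\lesssim m^2+\epsilon^{1/10}m^{9/10}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{Lw}, we only need to treat the first three terms in \eqref{Theta}.

\textbf{Estimate for $\|\nabla v\|_{L^\infty}$.} Let $F$ have zero horizontal average, with Fourier coefficients $F_n(x_2)$. The one-dimensional Agmon inequality and $\sum_{n\ne0}|n|^{-1-\delta}<\infty$ give
\[
\|F\|_{L^\infty}\lesssim\sum_{n\ne0}\|F_n\|_{L^2}^{1/2}\|F_n\|_{H^1}^{1/2}\lesssim\|\p_1F\|_{L^2}^{1/2}\|F\|_{H^{1+\delta}}^{1/2}.
\]
We take $F=\nabla v$. Since $\p_1v_1=-\p_2v_2$, we get $\|\nabla v\|_{L^\infty}\lesssim\|v_2\|_{H^2}^{1/2}\|v\|_{H^{2+\delta}}^{1/2}$. By \eqref{d3} and \eqref{d4},
\[
\wn{\|\nabla v\|_{L^\infty}}_{(2k-1-\delta)/8}\lesssim m .
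\]
The exponent is larger than $1/2$, so $\int_0^T\|\nabla v\|_{L^\infty}dt\lesssim m$.

\textbf{Estimate for $\|v\|_{H^k}\|\p_1\xi\|_{H^{1+\delta}}$.} Let $\lambda:=\min\{1,k-2-\delta\}>1/2$. Interpolation between $H^{k-2}$ and $H^{k-1}$ gives
\[
\|\p_1\xi\|_{H^{1+\delta}}\lesssim\|\p_1\xi\|_{H^{k-2}}^\lambda\,m^{1-\lambda},
\]
so this factor is $O(m)$ in $L^{2/\lambda}(0,T)$. By \eqref{d3}, $\jt^{1/4}\|v\|_{H^k}$ is $O(m)$ in $L^2(0,T)$. Finally $\jt^{-1/4}\in L^{2/(1-\lambda)}(0,\infty)$, because $\lambda>1/2$. H\"older's inequality bounds the time integral of the product by $Cm^2$.

\textbf{Estimate for $\|v_2\|_{H^k}\|\xi\|_{H^{2+\delta}}$.} We interpolate:
\[
\|v_2\|_{H^k}\lesssim\|v_2\|_{H^2}^{1/(k-1)}\|v\|_{H^{k+1}}^{(k-2)/(k-1)}.
\]
By \eqref{d1}, \eqref{d3} and \eqref{d4}, the product satisfies $\wn{\|v_2\|_{H^k}\|\xi\|_{H^{2+\delta}}}_a\lesssim m^2$, with
\[
4a=\frac k{k-1}+k-2-\delta=(k-1)+\frac1{k-1}-\delta>\frac{13}6-\delta>2 .
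\]
Its time integral is therefore $O(m^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
Suppose that \eqref{boot} holds on $[0,T]$. Proposition~\ref{Ptop} and Lemma~\ref{Lint} give
\[
m^2\lesssim\epsilon^2+m^3+\epsilon^{1/10}m^{19/10}.
\]
For $\delta_0$ small, this implies $m\lesssim\epsilon$. By Lemmas~\ref{Lw} and \ref{Lint}, the left side of \eqref{boot} is then at most $C\epsilon$, which is less than $\delta_0/2$ if $\epsilon_0$ is small. That left side is continuous in $T$ and is $O(\epsilon)$ at $T=0$. Hence \eqref{boot} holds for all $T$, and all the estimates of this section hold on $[0,\infty)$ with $m\lesssim\epsilon$.

Writing $\rho-\rho_s=(R-\rho_s)(\zeta)+\rho_s(\zeta)-\rho_s$ and using \eqref{comp} and Lemma~\ref{Ldis}, we get $\|\rho-\rho_s\|_{H^k}\lesssim\epsilon$. The other bounds in \eqref{stab} are in Lemmas~\ref{Lw} and \ref{Lint}. The estimates \eqref{dec} follow from \eqref{d1}, \eqref{d2} and Lemma~\ref{Lpot}. Finally, Proposition~\ref{Ptop} gives $\xi(t)\to0$ in $H^k$. By continuity of composition, $\rho(t)=R(x_2-\xi)\to R$ in $H^k$. \qed

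\section{Optimality of the decay rate and of the upper threshold}\label{Sopt}
In this section $\rho_s$ is smooth and satisfies \eqref{gam}, and $u_0=0$.

\subsection{Proof of Theorem~\ref{T3}(i)}
Fix a nonzero $\chi\in C_c^\infty(0,1)$. For large $N$, put $\varphi:=\chi(x_2)\cos(Nx_2)\cos x_1$. Take $\theta_0=a\varphi$, with $a>0$ so small that Theorem~\ref{T2} applies. The function $\theta=\rho-\rho_s$ satisfies
\[
\frac d{dt}\int\theta\varphi\,dx=-\int\rho_s'u_2\varphi\,dx+\int\theta\,u\cdot\nabla\varphi\,dx .
\]
Let $F(x_2):=\int_\T u_2\cos x_1\,dx_1$. By incompressibility, $F'=-\int_\T u_1\sin x_1\,dx_1$, so $\|F\|_{H^2}\lesssim\|\nabla u\|_{L^2}$. Two integrations by parts in $x_2$ therefore bound the first term on the right by $CN^{-2}\|\nabla u\|_{L^2}$.

The energy identity and Lemma~\ref{Lpot} give $\int_0^\infty\|\nabla u\|_{L^2}^2dt\le E_T(0)\lesssim a^2$, uniformly in $N$. The second term is at most $C_Na^2$, by Theorem~\ref{T2}. Since $\bar\varphi=0$, we conclude that
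\[
\|\rho(T)-\rho_0^*\|_{L^2}\gtrsim\int\theta(T)\varphi\,dx\ge ca-CaT^{1/2}N^{-2}-C_NTa^2 .
\]
Choose $N$ to be a large multiple of $T^{1/4}$, and then take $a$ small. As $\|\theta_0\|_{H^k}\lesssim aN^k$, the claim follows. \qed

\subsection{An almost conserved quantity on the wall}
Fix $k_0\in(4,9/2)$. We consider data of the form
\begin{equation}\label{wdata}
\theta_0=\eta(x_2)\cos x_1,\qquad\eta\in C_c^\infty([0,1)),\qquad\eta(x_2)=Kx_2^4\ \text{ near }x_2=0,
\end{equation}
with $\epsilon:=\|\theta_0\|_{H^{k_0}}$ so small that Section~\ref{Ssta} applies with exponent $k_0$. Constants may depend on $k_0$.

\begin{proposition}\label{Pwall}
For such data,
\begin{equation}\label{wall}
|K|\lesssim\epsilon^2+\liminf_{\ell\to0}\int_0^\infty\min\big\{\ell^{-1/2}\|\rho-\bar\rho\|_{L^2},\ \ell^{3/2}\|\rho-\bar\rho\|_{H^2}\big\}\,dt .
\end{equation}
\end{proposition}
\begin{proof}
Fix $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. For $0<\ell<1$, put $\chi_\ell:=\ell^{-1}\chi(x_2/\ell)$ and $\varphi:=\chi_\ell\cos x_1$. The vorticity $\omega=\p_1u_2-\p_2u_1$ satisfies $\p_1\omega=\Delta u_2$. Applying $\p_1$ to the vorticity equation, we get
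\[
\Delta^2u_2=\p_1^2\rho+\p_t\Delta u_2+\p_1(u\cdot\nabla\omega).
\]
Combining this with \eqref{xi} gives
\begin{align*}
\frac d{dt}\int(\xi\Delta^2\varphi-u_2\Delta\varphi)\,dx&=-\int(\rho-\bar\rho)\varphi\,dx-\int(u\cdot\nabla\omega)\p_1\varphi\,dx+\int\xi\,u\cdot\nabla\Delta^2\varphi\,dx\\
&=:I_1+I_2+I_3 .
\end{align*}
Since $u_0=0$ and $\xi,u\to0$ in $L^2$, integration in time yields
\begin{equation}\label{wall2}
\Big|\int\Delta^2\xi_0\,\varphi\,dx\Big|\le\int_0^\infty\big(|I_1|+|I_2|+|I_3|\big)\,dt .
\end{equation}

In the notation of Lemma~\ref{Ldis}, near $x_2=0$ we have
\[
y=x_2-\frac{Kx_2^4\cos x_1}{|\rho_s'(0)|}+O(x_2^5),\qquad\bar h(c)=c+O(c^5).
\]
So $\xi_0$ is smooth and $\Delta^2\xi_0(x_1,0)=24K\cos x_1/|\rho_s'(0)|$. As $\ell\to0$, the left side of \eqref{wall2} therefore tends to $24\pi|K|/|\rho_s'(0)|$.

\textbf{Estimates for $I_1$ and $I_2$.} We have $|I_1|\lesssim\ell^{-1/2}\|\rho-\bar\rho\|_{L^2(x_2<\ell)}$. Since $\rho-\bar\rho\in H^2_0$, this is bounded by the integrand in \eqref{wall}. Since $|u|\le\ell\|\nabla u\|_{L^\infty}$ on the support of $\varphi$, we have $|I_2|\lesssim\ell^{1/2}\|\nabla u\|_{L^\infty}\|u\|_{H^2}$. The time integral of this term tends to zero with $\ell$, by \eqref{stab}.

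\textbf{Estimate for $I_3$.} Put
\[
A_1(x_2):=\int_\T\xi u_1\sin x_1\,dx_1,\qquad A_2(x_2):=\int_\T\xi u_2\cos x_1\,dx_1 .
\]
Then
\[
I_3=\int_0^1\Big(-A_1\,(\p_2^2-1)^2\chi_\ell+A_2\,(\p_2^2-1)^2\chi_\ell'\Big)dx_2 .
\]
At $x_2=0$, the functions $\xi$ and $u_2$ vanish to second order, and $u_1$ vanishes to first order. We apply Taylor's formula in $x_2$ with values in $L^2(\T)$, using $\|\p_2^jF\|_{L^\infty_{x_2}L^2_{x_1}}\lesssim\|F\|_{H^{j+1}}$. This gives numbers $a_1,a_2$ with $|a_i|\lesssim\mathcal N$ and
\[
|A_1-a_1x_2^3|\lesssim\mathcal Nx_2^4,\qquad|A_2-a_2x_2^4|\lesssim\mathcal Nx_2^5,
\]
where $\mathcal N:=\|\xi\|_{H^3}\|u\|_{H^4}+\|\xi\|_{H^4}\|u\|_{H^3}$. Now $\int x_2^3\chi_\ell^{(4)}=\int x_2^4\chi_\ell^{(5)}=0$ and $\|\chi_\ell^{(j)}\|_{L^1}\lesssim\ell^{-j}$. Hence $|I_3|\lesssim\mathcal N$, uniformly in $\ell$.

Finally, we split $u=v+w$ in $\mathcal N$. The part with $w$ has time integral $O(\epsilon^2)$, by Lemma~\ref{Lw}. By \eqref{d1} and \eqref{d3}, the part with $v$ is $O(\epsilon^2)$ in the norm $\wn{\cdot}_{(k_0-3)/2}$, and $(k_0-3)/2>1/2$. Thus $\int_0^\infty|I_3|\,dt\lesssim\epsilon^2$.
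\end{proof}

We also need the fact that a bounded Sobolev norm, of any order, forces decay.

\begin{lemma}\label{Lhigh}
For the data above, suppose that $\limsup_{t\to\infty}\|\rho-\bar\rho\|_{H^k}<M$ for some $k\ge9/2$. Then, for all large $t$,
\[
\|\rho-\rho_0^*\|_{L^2}\le C_kMt^{-k/4},\qquad\|\rho-\bar\rho\|_{H^2}\le C_kMt^{-(k-2)/4}.
\]
\end{lemma}
\begin{proof}
Let $\widetilde\Psi$ be the primitive of $\Psi$ in $x_1$ with zero horizontal average. Then $\widetilde\Psi\in H^2_0$, $\Delta^2\widetilde\Psi=\rho-\bar\rho$ and $\|\widetilde\Psi\|_{H^2}\lesssim\|\nabla v\|_{L^2}$. Interpolating $H^4$ between $H^2$ and $H^{k+4}$ gives, for large $t$,
\[
\|\rho-\bar\rho\|_{L^2}\lesssim\|\nabla v\|_{L^2}^{k/(k+2)}M^{2/(k+2)}.
\]
By Lemma~\ref{Lpot}, $\mathcal E\lesssim\mathcal D+\mathcal D^{k/(k+2)}M^{4/(k+2)}$. We also have $\mathcal E\le M^2$ for large $t$, since $\mathcal E\to0$. Hence $\mathcal E^{1+2/k}\lesssim M^{4/k}\mathcal D$. Inserting this into \eqref{lya} and integrating, we obtain $\mathcal E\lesssim M^2t^{-k/2}$ for large $t$. This is the first bound, and the second follows by interpolation.
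\end{proof}

\subsection{Proof of Theorem~\ref{T3}(ii) and (iii)}
For (ii), take $k_0=17/4$. Points have zero $H^{1/2}$ capacity on the line. So, for any $K$, there is a smooth function on $[0,1]$ that equals $24K$ near $0$ and has arbitrarily small $H^{1/2}$ norm. Integrating it four times from $0$ and multiplying by a fixed cutoff, we obtain data \eqref{wdata} with $\|\theta_0\|_{H^{9/2}}$ arbitrarily small.

Suppose that $\limsup_{t\to\infty}\|\rho-\rho_s\|_{H^{9/2}}\le M$. Then Lemma~\ref{Lhigh} applies with $k=9/2$ and a constant multiple of $M$. Bounded time intervals do not contribute to the limit in \eqref{wall}. Therefore
\[
|K|\lesssim\epsilon^2+M\liminf_{\ell\to0}\int_0^\infty\min\{\ell^{-1/2}t^{-9/8},\ \ell^{3/2}t^{-5/8}\}\,dt\lesssim\epsilon^2+M,
\]
because the substitution $t=\ell^{-4}t'$ shows that the integral is finite and independent of $\ell$. This is a contradiction if $K$ is large in terms of $M$.

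For (iii), let $\phi$ be of the form \eqref{wdata} with $K=1$. By Lemma~\ref{Lhigh}, the first assertion follows from the second, and it suffices to prove the second for $9/2<k\le5$. Put $\alpha:=k/4>9/8$. Choose $k_0<9/2$ so close to $9/2$ that
\[
\alpha':=\alpha(1-2/k_0)\in(5/8,1).
\]
Let $\theta_0=a\phi$ with $a$ small, and suppose that $\|\rho-\rho_0^*\|_{L^2}=O(\jt^{-\alpha})$. Interpolation with the $H^{k_0}$ bound gives $\|\rho-\bar\rho\|_{H^2}=O(\jt^{-\alpha'})$. Splitting the integral in \eqref{wall} at $t=\ell^{-4}$, we see that it is
\[
O\big(\ell^{4\alpha-9/2}+\ell^{4\alpha'-5/2}\big),
\]
which tends to zero. So \eqref{wall} reduces to $a\le Ca^2$, with $C$ depending only on $k_0$, $\rho_s$ and $\phi$. This fails for small $a$. \qed

\appendix
\section{Smoothing with zero boundary values}\label{App}
We construct the operators $S_N$ satisfying \eqref{S1} and \eqref{S2}. Let $\mathsf E$ be an extension operator from $\Omega$ to $\T\times\R$ that is bounded on $W^{1,\infty}$ and on $H^r$ for $0\le r\le4$. Let $\chi\in C_c^\infty(\R^2)$ be even and equal to $1$ near the origin, and let $\vartheta\in C_c^\infty(-1,1)$ satisfy $\vartheta(0)=1$. For $a$ vanishing on $\p\Omega$ and $N\ge1$, put $a^\flat:=\chi(D/N)\mathsf Ea$ and
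\[
S_Na:=a^\flat-\vartheta(Nx_2)\,a^\flat(x_1,0)-\vartheta(N(1-x_2))\,a^\flat(x_1,1).
\]
This function is smooth and vanishes on both walls.

The bounds \eqref{S1} and \eqref{S2} with $a^\flat$ in place of $S_Na$ follow from standard properties of mollifiers and from Plancherel's theorem. It remains to estimate the corrections. By symmetry we consider only the first. Put $e:=a^\flat-\mathsf Ea$. Since $a$ vanishes on the wall, $a^\flat(\cdot,0)=e(\cdot,0)$, and this function has frequencies $O(N)$. Its supremum is $O(N^{-1}\|\nabla a\|_{L^\infty})$, so Bernstein's inequality gives \eqref{S1}.

Since $e$ has frequencies $\gtrsim N$, the trace inequality gives
\[
\|e(\cdot,0)\|_{L^2(\T)}\lesssim\|e\|_{L^2}^{1/2}\|e\|_{H^1}^{1/2}\lesssim N^{-1/2}\|e\|_{H^1}.
\]
The correction therefore contributes at most $CN^{-1}\|e\|_{H^1}$ to $\kappa_N(a)$. For $1<r<4$, Plancherel's theorem gives
\[
\int_1^\infty N^{2r-3}\|e\|_{H^1}^2\,dN\lesssim\|a\|_{H^r}^2,
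\]
which completes the proof of \eqref{S2}.

\end{document}
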